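\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\rmh}{\mathrm h}
\newcommand{\rme}{\mathrm e}
\newcommand{\calP}{\mathcal P}
\newcommand{\calM}{\mathcal M}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\begin{center}
\Large\bf Goormaghtigh's equation with one fixed base,\\
and the number of representations by repunits
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\bf Abstract.}
We prove that for each fixed $x\ge2$ the equation
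\[
\frac{x^m-1}{x-1}=\frac{y^n-1}{y-1}\qquad(y\ge 2,\ y\ne x,\ m,n\ge3)
\]
has only finitely many solutions $(y,m,n)$, and that they can be effectively determined. We also prove that a large integer $N$ is a repunit with at least three digits in $O((\log\log N)^5\log\log\log N)$ bases. The previous bound was $(\log N)^{1/2+o(1)}$. Both results rest on an estimate for linear forms in logarithms which takes advantage of numbers close to $1$, even when other numbers in the form are far from $1$.

\section{Introduction}

A {\em repunit} in base $x$ is an integer all of whose digits in that base are equal to $1$. Every $N\ge 3$ is a repunit with two digits in base $N-1$, so we only consider repunits with at least three digits. Two such numbers are known to occur in two bases: $31$, in bases $2$ and $5$, and $8191$, in bases $2$ and $90$. It is conjectured that there are no others. This paper deals with two open questions which the conjecture contains. We first recall what is known about them.

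\subsection{About Goormaghtigh's equation}

The conjecture concerns the equation
\begin{equation}\label{G}
\frac{x^m-1}{x-1}=\frac{y^n-1}{y-1},\qquad x,y\ge2,\quad x\ne y,\quad m,n\ge3.
\end{equation}
Davenport, Lewis and Schinzel \cite{DLS} proved that it has finitely many solutions when both exponents are fixed. Balasubramanian and Shorey \cite{BaS} did so when the prime factors of both bases are bounded. Under the assumption $\gcd(m-1,n-1)>1$, finiteness is known when the ratio of the exponents is bounded (Bugeaud and Shorey \cite{BuS}, after \cite{NS}) and when the smaller exponent is fixed (Bennett, Gherga and Kreso \cite{BGK}).

Bennett, Garbuz and Marten \cite[\S1]{BGM} point out that finiteness is not known when just one variable is fixed. The case $x=2$ asks whether only finitely many numbers $2^m-1$ are repunits in a second base.

\subsection{About the number of representations}

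Let $\nu(N)$ be the number of solutions of
\begin{equation}\label{rep}
N=\frac{x^m-1}{x-1},\qquad x\ge2,\quad m\ge3.
\end{equation}
The conjecture predicts $\nu(N)\le2$. Loxton \cite{Lo} proved $\nu(N)\le(\log N)^{1/2+o(1)}$. For the solutions with $x$ prime, Luca obtained the bound $(\log N)^{1/4+o(1)}$. We refer to Yamada \cite{Ya} for an account of these results and for a bound on the sum of the reciprocals of the bases.

\subsection{About linear forms in logarithms}

For a positive rational number in lowest terms, put $\rmh(p/q)=\log\max\{p,q\}$. A solution of \eqref{G} makes the linear form
\[
(n-1)\log y+\log\frac y{y-1}-\log\frac{x^m}{x-1}
\]
smaller than $y^{-(n-1)}$ in absolute value. Let $x$ be fixed. Two numbers of height $\log y$ occur here, so the standard lower bounds have $(\log y)^2$ in the exponent, and this does not bound $n$. Since the work of Shorey \cite{Sh}, much better bounds are known when {\em all} the numbers are close to $1$. In our form only $y/(y-1)$ has this property. We shall see that this is enough to remove one factor $\log y$.

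\subsection{The main results}

\begin{theorem}\label{T1}
Let $x\ge2$. In every solution of \eqref{G}, the numbers $y,m,n$ are bounded by an effectively computable constant depending only on $x$.
\end{theorem}

\begin{theorem}\label{T2}
{\rm(a)} For large $N$ we have $\nu(N)\ll(\log\log N)^5\log\log\log N$.

\noindent{\rm(b)} For every $\epsilon>0$, the number of solutions of \eqref{rep} with $m\ge(\log N)^\epsilon$ is bounded in terms of $\epsilon$ only.
\end{theorem}

We do not prove that $\nu(N)$ is bounded, nor that \eqref{G} has finitely many solutions when all four variables are free.

Theorem \ref{T1} is deduced from the following lower bound, in which $H$ occurs to the first power.

\begin{theorem}\label{T3}
Let $\Gamma$ be the multiplicative group generated by $s\ge1$ distinct primes, and let $\kappa=2s^2+9s+6$. There is an effectively computable $C=C(\Gamma)$ with the following property. Let $d\ge2$ be an integer, let $H\ge1$ and $a\ge1$ be real, and let $y,\beta\in\Q_{>0}$ and $\gamma\in\Gamma$ satisfy
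\[
\rmh(y)\le H,\quad\rmh(\beta)\le H,\quad\rmh(\gamma)\le2dH,\quad|\log\beta|\le\rme^{-H/a}.
\]
If $\Lambda=d\log y+\log\beta-\log\gamma$ is not zero, then
\[
\log|\Lambda|\ge-CH(a+\log d)^\kappa.
\]
\end{theorem}

Here is a second application.

\begin{corollary}\label{C}
Let $\Gamma$ be as above and let $t,A\ge1$. Let $f\in\Z[Y]$ have $f(0)\ne0$ and at most $t$ nonzero coefficients, all of absolute value at most $A$. If $|f(y)|\in\Gamma$ for some integer $y\ge16A^2$, then $\deg f$ is effectively bounded in terms of $\Gamma,t,A$.
\end{corollary}

The main tool is Proposition \ref{P}, proved in \S\ref{S2}. Its framework is Schneider's method with Laurent's interpolation determinants and Fel'dman's binomial polynomials (see \cite{La,W}). The new point is to split the additive variables into two groups. Those attached to numbers close to $1$ need only a very short Taylor expansion, so they can be given a very small degree. Theorem \ref{T3} is proved in \S\ref{S3}, and Theorem \ref{T1} and Corollary \ref{C} in \S\ref{S4}. In \S\ref{S5} we prove Theorem \ref{T2} by treating many representations simultaneously, as Loxton did.

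\section{Diophantine tools}\label{S2}

\subsection{Known estimates}

For $\beta\in\Q_{>0}$ with $\beta\ne1$, we have Liouville's inequality
\begin{equation}\label{Liou}
|\log\beta|\ge\rme^{-\rmh(\beta)}.
\end{equation}
We also need two classical results.

\begin{lemma}[Matveev \cite{Ma}]\label{Mat}
Let $\alpha_1,\dots,\alpha_l\in\Q_{>0}$, and let $b_1,\dots,b_l$ be integers of absolute value at most $b$, where $b\ge3$. If $\Lambda=\sum b_j\log\alpha_j\ne0$, then
\[
\log|\Lambda|\ge-c(l)\,(\log b)\prod_j\max\{1,\rmh(\alpha_j)\},
\]
where $c(l)$ is effectively computable.
\end{lemma}

\begin{lemma}[Schinzel and Tijdeman \cite{ST}]\label{SchT}
Let $F\in\Z[Y]$ have at least two distinct complex roots. If $F(y)=x^m$ in integers with $x\ge2$, then $m$ is effectively bounded in terms of $F$.
\end{lemma}

\subsection{A zero estimate}

Let $s\ge0$, $k\ge1$, $\Omega\ge K\ge1$ and $B\ge1$ be integers. Denote the coordinates of $\C^{s+k}$ by $z_1,\dots,z_s,w_1,\dots,w_k$. Let $V$ be a linear subspace of dimension $r$, and let $\rho$ be the rank of the forms $z_1,\dots,z_s$ on $V$. Put
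\[
D(V)=(r+1)\binom r\rho\Omega^\rho K^{r-\rho}.
\]
Choose $\rho$ of the $z_i$ which are independent on $V$, and complete them by $r-\rho$ of the $w_j$ into a system of coordinates on $V$.

Let $G=V\times\C^\times$, with last coordinate $X$. We write its group law additively. Let $\calP$ be the space of polynomials on $G$ of total degree at most $\Omega$ in the chosen $z_i$, of total degree at most $K$ in the chosen $w_j$, and of degree at most $B$ in $X$.

The next lemma is a special case of Philippon's zero estimate \cite{Ph}. We recall the short geometric proof, which goes back to Moreau \cite{Mo}.

\begin{lemma}\label{zero}
Let $\Sigma\subset G$ be finite and contain the neutral element. Assume that a nonzero $P\in\calP$ vanishes at all sums of $r+1$ elements of $\Sigma$. Then there is a linear subspace $V'\subset V$, of dimension $r'$, such that one of the following holds:
\begin{itemize}
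\item[\rm(a)] $V'\ne V$, and $\Sigma$ meets at most $D(V)/D(V')$ cosets of $V'\times\C^\times$;
\item[\rm(b)] $\Sigma$ meets at most $BD(V)/K^{r'}$ cosets of $V'\times\{1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Embed $G$ in a projective space by means of $\calP$. Its closure is $\PP^\rho\times\PP^{r-\rho}\times\PP^1$, polarized by $(\Omega,K,B)$, so $\deg G=BD(V)$. The space $\calP$ is stable under translations, which therefore preserve degrees.

For $0\le j\le r+1$, let $Z_j$ be the set of $g\in G$ such that $P(g+\sigma)=0$ whenever $\sigma$ is a sum of $j$ elements of $\Sigma$. These $r+2$ sets decrease, are nonempty, and have dimension at most $r$. Hence some $Z_j$ and $Z_{j+1}$ have the same dimension. Let $Y$ be a common component of that dimension, and let $G'\neq G$ be the identity component of its stabilizer.

The set $\{g:g+Y\subset Z_j\}$ contains $\Sigma$, is a finite union of cosets of $G'$, and is cut out in $G$ by elements of $\calP$. By B\'ezout's inequality, $\Sigma$ meets at most $\deg G/\deg G'$ cosets of $G'$.

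Now $G'$ is $V'\times\C^\times$ or $V'\times\{1\}$ for some subspace $V'$. Let $\rho'$ be the rank of the $z_i$ on $V'$. Then $V'$ has a system of coordinates made of $\rho'$ of the chosen $z_i$ and $r'-\rho'$ of the chosen $w_j$. Expand $\deg G'$ in terms of the three hyperplane classes. All intersection numbers are nonnegative, and the one corresponding to these coordinates is at least $1$. So $\deg G'\ge BD(V')$ in the first case, and $\deg G'\ge\Omega^{\rho'}K^{r'-\rho'}\ge K^{r'}$ in the second.
\end{proof}

\subsection{The determinant estimate}

We write $|\cdot|$ for the maximum norm. When $s=0$, the quantities $|z|$ and $\xi(z)$ below are $0$.

\begin{proposition}\label{P}
Let $s\ge0$ and $k\ge1$. Let $z$, $w$, $X$ be homomorphisms from an abelian group to $\Z^s$, $\Z^k$, $\Q_{>0}$ respectively. Let $\Sigma_0$ be a finite subset of this group, and let $\Sigma^*$ be the set of sums of $s+k+1$ elements of $\Sigma_0-\Sigma_0$. Let $U>0$, and let $\Omega,K,B,T,J$ be positive integers with
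\begin{equation}\label{par}
\Omega\ge K\ge kJ,\qquad B\ge6(2+T/\Omega)^s.
\end{equation}
Assume the following.
\begin{itemize}
\item[\rm(i)] There are linear forms $\xi$ on $\R^s$ and $\eta$ on $\R^k$ such that, on $\Sigma^*$,
\[
|\log X-\xi(z)-\eta(w)|\le\rme^{-2U},\quad
\rme B|\xi(z)|\le T\rme^{-2U/T},\quad
B|\eta(w)|\le\rme^{-2U/J}.
\]
\item[\rm(ii)] On $\Sigma^*$, each of the numbers
\[
B(1+\rmh(X)),\qquad\Omega\bigl(s+\log(1+|z|/\Omega)\bigr),\qquad K\log(4+|w|)
\]
is at most $U/20$.
\item[\rm(iii)] The map $(z,w)$ is injective on $\Sigma_0$. For every affine subspace $A$ of $\C^{s+k}$, at most $K^{\dim A}$ elements of $\Sigma_0$ have $(z,w)\in A$ and a prescribed value of $X$.
\end{itemize}
Then $\sharp\Sigma_0\le8^{s+k}B\,\Omega^sK^k$.
\end{proposition}

\begin{proof}
Suppose that the conclusion fails. We identify $\Sigma_0$ with its image under $(z,w)$.

\medskip\noindent$\bullet$ {\bf Choice of a subspace.}
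The device of passing to an extremal subgroup comes from \cite{PW}. Among the affine subspaces $A$ of $\C^{s+k}$, choose one which maximizes
\[
\frac{\sharp(\Sigma_0\cap A)}{2^rD(V)},
\]
where $V$ is the direction of $A$ and $r=\dim V$. The choice $A=\C^{s+k}$ shows that the maximum exceeds $B$. Fix $\sigma_0\in\Sigma_0\cap A$ and put $\Sigma=(\Sigma_0\cap A)-\sigma_0$. Then $\sharp\Sigma>BD(V)$. The map $(z,w,X)$ sends $\Sigma$ injectively into $G=V\times\C^\times$.

Let $V'\subset V$ have dimension $r'$. By maximality, $\Sigma$ meets at least $2^{r-r'}D(V)/D(V')$ cosets of $V'\times\C^\times$. By (iii), it meets at least $\sharp\Sigma/K^{r'}>BD(V)/K^{r'}$ cosets of $V'\times\{1\}$. So both conclusions of Lemma \ref{zero} are excluded. Hence no nonzero element of $\calP$ vanishes on the image of $\Sigma^*\cap(z,w)^{-1}(V)$.

\medskip\noindent$\bullet$ {\bf Lower bound.}
The space $\calP$ has a basis consisting of the functions $FX^b$, where $0\le b\le B$ and
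\[
F=\prod_i\binom{z_i}{\mu_i}\prod_jw_j^{\lambda_j},\qquad\sum\mu_i\le\Omega,\quad\sum\lambda_j\le K.
\]
The products run over the chosen coordinates. On $\Sigma^*$ each $F$ takes integer values. Since $\bigl|\binom{z_i}{\mu_i}\bigr|\le(1+|z|/\Omega)^{\mu_i}\rme^\Omega$, condition (ii) gives $|F|\le\rme^{U/10}$ there. It also gives $U\ge120$ and
\[
\Delta:=\dim\calP=(B+1)\binom{\Omega+\rho}\rho\binom{K+r-\rho}{r-\rho}\le\rme^B\rme^{s\Omega}4^K\le\rme^{3U/20}.
\]
By the first step there are $\Delta$ points of $\Sigma^*$, with $(z,w)\in V$, at which the values of this basis form a nonsingular matrix $\calM$. Its rows correspond to the functions and its columns to the points. Multiplying each column by the $B$th power of the denominator of $X$, we get
\begin{equation}\label{low}
|\det\calM|\ge\rme^{-\Delta U/20}.
\end{equation}

\medskip\noindent$\bullet$ {\bf Upper bound.}
For $0\le b\le B$, put
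\[
R_b=\sum_{i<T}\frac{(b\,\xi(z))^i}{i!}\;\sum_{j<J}\frac{(b\,\eta(w))^j}{j!}.
\]
On $\Sigma^*$ we have $|b\,\eta(w)|\le1$ and $|b\,\xi(z)|\le B\rmh(X)+2\le U/20-1$. By (i), both $|b\,\xi(z)|^T/T!$ and $|b\,\eta(w)|^J$ are at most $\rme^{-2U}$. Taylor's formula gives
\[
|X^b-R_b|\le(2B+2)\rme^{U/20}\rme^{-2U}\le\rme^{-U}.
\]
Write $\calM=\calM_1+\calM_2$, where $\calM_1$ is the matrix of the values of the $FR_b$. The entries of $\calM_1$ are at most $2\rme^{3U/20}$ in absolute value, and those of $\calM_2$ at most $\rme^{U/10-U}$.

On $V$, every $z_i$ is a linear combination of the chosen $z_i$, and every $w_j$ is a linear combination of the chosen $z_i$ and $w_j$. Hence $FR_b$ has degree at most $\Omega+T+J$ in the chosen $z_i$ and at most $K+J$ in the chosen $w_j$. It does not involve $X$. By \eqref{par},
\[
\operatorname{rank}\calM_1\le\frac\Delta{B+1}\Bigl(1+\frac{T+J}\Omega\Bigr)^s\Bigl(1+\frac JK\Bigr)^k\le\frac\Delta2.
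\]
Expand $\det(\calM_1+\calM_2)$ by multilinearity in the rows. A nonzero term takes at least $\Delta/2$ rows from $\calM_2$. Therefore
\[
|\det\calM|\le2^\Delta\Delta!\,(2\rme^{3U/20})^\Delta\rme^{-\Delta U/2}\le\bigl(4\Delta\rme^{-7U/20}\bigr)^\Delta\le\bigl(4\rme^{-U/5}\bigr)^\Delta.
\]
Since $U\ge120$, this contradicts \eqref{low}.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S3}

Let $p_1,\dots,p_s$ be the primes generating $\Gamma$, and write $\gamma=\prod p_j^{b_j}$. Then $|b_j|\le3dH$. The letter $c$ denotes effective constants depending only on $\Gamma$.

Replacing $H$ by $\lceil H\rceil$ and $a$ by $2a$, we may assume that $H$ is an integer. Let $\theta$ be the least integer which is at least $\max\{a,\log d,\theta_0\}$, where $\theta_0$ is sufficiently large in terms of $\Gamma$. Put
\[
B=\theta^{2s+1},\qquad S=B^{s+3},\qquad U=\theta BSH=\theta^{\kappa-1}H.
\]
It suffices to prove $|\Lambda|\ge\rme^{-3U}$.

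If $d<S$, this follows from \eqref{Liou}, because $\rmh(y^d\beta/\gamma)\le4SH$. If $H<\theta^4$, it follows from Lemma \ref{Mat}, which gives $\log|\Lambda|\ge-cH^2\log(3dH)\ge-c\theta^5H$. So assume
\[
d\ge S,\qquad H\ge\theta^4,\qquad0<|\Lambda|<\rme^{-3U}.
\]

\subsection{The parameters}

We apply Proposition \ref{P} with $k=1$. For $(u_1,\dots,u_s,v,v')\in\Z^{s+2}$, put
\[
z_j=du_j+vb_j,\qquad w=dv'-v,\qquad X=p_1^{u_1}\cdots p_s^{u_s}\,y^v\beta^{v'}.
\]
Eliminating $\log y$, we find
\begin{equation}\label{logX}
d\log X=\sum_jz_j\log p_j+w\log\beta+v\Lambda.
\end{equation}
Accordingly we take $\xi(z)=d^{-1}\sum z_j\log p_j$ and $\eta(w)=d^{-1}w\log\beta$. Let $\Sigma_0$ be the box defined by $0\le u_j<SH$ and $0\le v,v'<S$. Choose
\[
T=2U,\qquad\Omega=U/\theta^2,\qquad K=J=4\theta U/H=4\theta^2BS.
\]
These are integers, and they satisfy \eqref{par}.

\subsection{Conditions (i) and (ii)}

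On $\Sigma^*$ we have
\[
|v|\le cS,\qquad\rmh(X)\le cSH,\qquad|z|\le cdSH,\qquad|w|\le cdS.
\]
Hence $|v\Lambda/d|\le\rme^{-2U}$. Since $H\ge\theta^4$, we also have
\[
B|\eta(w)|\le cBS\rme^{-H/\theta}\le\rme^{-H/(2\theta)}=\rme^{-2U/J}.
\]
By \eqref{logX} it follows that $|\xi(z)|\le cSH$. So $\rme B|\xi(z)|\le cU/\theta\le T/\rme$, and (i) holds.

Next, $|z|/\Omega\le c\theta d/B\le d$ and $\log d\le\theta$. The three numbers in (ii) are therefore at most $cU/\theta$, $2U/\theta$ and $8\theta^2U/H$ respectively. So (ii) holds.

\subsection{Condition (iii) and conclusion}

Since $S\le d$, the value of $w$ determines $v$ and $v'$ on $\Sigma_0$. Then $z$ determines the $u_j$. Thus $(z,w)$ is injective on $\Sigma_0$.

Consider an element of $\Sigma_0-\Sigma_0$ with $X=1$. By \eqref{logX},
\[
\Bigl|\sum_jz_j\log p_j\Bigr|\le3dS\rme^{-H/\theta}\le\rme^{-H/(2\theta)}\le\exp(-H^{3/4}/2).
\]
If $z\ne0$, Lemma \ref{Mat} bounds the left-hand side from below by $\exp(-c(\theta+\log H))$. This is impossible, since $H\ge\theta^4$ and $\theta$ is large. So $z=0$, and $w\log\beta=-v\Lambda$.

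By \eqref{Liou}, $|w\log\beta|$ is either $0$ or at least $\rme^{-H}$, whereas $|v\Lambda|\le S\rme^{-3U}<\rme^{-H}$. Hence $v\Lambda=0$. This gives $v=0$, and then $u_1=\dots=u_s=0$. So $X$ takes each value at most $S\le K$ times on $\Sigma_0$, and (iii) follows.

Proposition \ref{P} now yields
\[
(SH)^sS^2\le8^{s+1}B\,(BSH/\theta)^s\cdot4\theta^2BS.
\]
This implies $S\le4\cdot8^{s+1}\theta B^{s+2}$, which contradicts $S=B^{s+3}$. Theorem \ref{T3} is proved.

\section{Proofs of Theorem \ref{T1} and Corollary \ref{C}}\label{S4}

For $x\ge2$, put $\alpha(x)=x/(x-1)$. If $(x,m)$ satisfies \eqref{rep} and $d=m-1$, then $x^d<N<2x^d$ and
\begin{equation}\label{delta}
d\log x+\log\alpha(x)=\log N+\delta(x),\qquad\delta(x)=\log\Bigl(1+\frac1{(x-1)N}\Bigr).
\end{equation}
We have $0<\delta(x)<1/N$. For a given $N$, distinct bases give distinct values of $\delta$.

\begin{proof}[Proof of Theorem \ref{T1}]
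It suffices to treat the solutions with $y>x$, since the others are then covered by the result for the bases $2,\dots,x-1$. Let $N$ be the common value of the two sides of \eqref{G}. Put
\[
d=n-1,\qquad\beta=\alpha(y),\qquad\gamma=\frac{x^m}{x-1},\qquad H=\log y,\qquad a=2.
\]
The number $\gamma$ lies in the group $\Gamma$ generated by the primes dividing $x(x-1)$. We have $\rmh(\beta)=H$, and $\log\beta\le1/(y-1)\le y^{-1/2}$ because $y\ge3$. From $x^m\le xN\le y^{d+2}$ we get $\rmh(\gamma)\le2dH$. By \eqref{delta}, the linear form of Theorem \ref{T3} is $\Lambda=\delta(y)-\delta(x)$. Hence $0<|\Lambda|<1/N<y^{-d}$, and that theorem gives
\[
d\log y\le C(\log y)(2+\log d)^\kappa.
\]
Thus $d$ is effectively bounded in terms of $x$.

For each of the remaining values of $d$, equation \eqref{G} reads $F(y)=x^m$, where
\[
F(Y)=(x-1)(Y^d+\dots+Y)+x.
\]
If $F$ had only one root, its two leading coefficients would force $F=(x-1)(Y+1/d)^d$. The constant term would then be smaller than $x$. So Lemma \ref{SchT} applies and bounds $m$, hence also $y$.
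\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Enlarge $\Gamma$ so that it contains the positive integers up to $A$. Let $d=\deg f\ge2$. Write $f=\sum_{i=1}^la_iY^{d-e_i}$, with $l\le t$, all $a_i\ne0$, and $0=e_1<\dots<e_l=d$. Put
\[
\beta_j=\sum_{i\le j}\frac{a_i}{a_1}y^{-e_i},\qquad\gamma=\frac{f(y)}{a_1}=y^d\beta_l.
\]
Since $y\ge16A^2$, we have $\beta_j\ge1/2$ and $|\log\beta_j|\le y^{-1/2}$. In particular $\gamma\in\Gamma$. We also have $\rmh(\beta_j)\le(e_j+1)\log y$ and $\rmh(\gamma)\le(d+1)\log y$.

For $j<l$, the first term of $\beta_l-\beta_j$ dominates the others, so
\[
0<|d\log y+\log\beta_j-\log\gamma|\le y^{1-e_{j+1}}.
\]
Theorem \ref{T3}, with $H=(e_j+1)\log y$ and $a=2(e_j+1)$, gives
\[
e_{j+1}\le1+C(e_j+1)(2e_j+2+\log d)^\kappa.
\]
By induction, $d=e_l$ is at most a constant times a fixed power of $\log d$. Hence $d$ is bounded.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S5}

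We put $L=\log N$ and assume that $N$ is large. For each solution of \eqref{rep}, we call $d=m-1$ an {\em exponent} of $N$. An exponent determines its base. When $d,d'$ are two exponents, their bases are denoted by $x,x'$.

\subsection{Large and small exponents}

\begin{lemma}\label{large}
At most one exponent satisfies $d\ge L^{3/4}$.
\end{lemma}

\begin{proof}
Suppose that $d$ and $d'$ are two such exponents. By \eqref{delta}, the form
\[
d\log x-d'\log x'+\log\bigl(\alpha(x)/\alpha(x')\bigr)
\]
is nonzero and has absolute value at most $\rme^{-L}$. The three heights are at most $2L^{1/4}$, and $d,d'\le2L$. Lemma \ref{Mat} gives $L\ll L^{3/4}\log L$, a contradiction.
\end{proof}

The next lemma is an instance of Runge's method, in the spirit of \cite{DLS,NS}.

\begin{lemma}\label{small}
Two exponents $d<d'\le L^{1/3}$ are coprime.
\end{lemma}

\begin{proof}
Let $p$ be a prime dividing both. Write $(1-u)^{-1/p}=\sum c_ju^j$. Then $0<c_j\le1$ and $c_j\in\Z[1/p]$. The $p$-adic valuation $v_p(c_j)=-j-v_p(j!)$ is strictly decreasing in $j$ and is at least $-2j$. Put
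\[
R=\sum_{j\le d/p}c_jx^{d/p-j},
\]
and define $R'$ in the same way from $x'$ and $d'$.

Since $N=x^d(1-1/x)^{-1}-1/(x-1)$, we have $|N^{1/p}-R|\le4/x$. Similarly $|N^{1/p}-R'|\le4/x'$. Moreover $v_p(R)=v_p(c_{d/p})\ne v_p(c_{d'/p})=v_p(R')$, so $R\ne R'$. Hence
\[
\rme^{-d'}\le p^{-2d'/p}\le|R-R'|\le8/x'.
\]
This contradicts $\log x'\ge(L-\log2)/d'$.
\end{proof}

\subsection{Common divisors of exponents}

Let $M$ and $a$ be positive integers with $aM\le2L^{4/5}$. Put
\[
H=L/M,\qquad H_0=H/(2a),\qquad\text{so that}\quad H_0\ge L^{1/5}/4.
\]
An exponent $d\in[M,aM]$ has a base with $2H_0-1\le\log x\le H$. Consequently
\begin{equation}\label{close}
\rmh(x)=\rmh(\alpha(x))\le H,\qquad0<\log\alpha(x)\le\rme^{-3H_0/2}.
\end{equation}

Bounds of the following kind are due to Bugeaud and Shorey \cite{BuS}. We derive the form we need from Proposition \ref{P}.

\begin{lemma}\label{gcd}
Two exponents $d<d'\le L^{4/5}$ satisfy $\gcd(d,d')\le10^{10}d'/d$.
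\end{lemma}

\begin{proof}
Take $M=d$, $a=\lceil d'/d\rceil$ and $S=2\cdot10^5a$. Suppose that $g=\gcd(d,d')\ge3000S$. Put
\[
f=d/g,\qquad\tau=x^{d/g}/x'^{\,d'/g},\qquad\beta=\alpha(x)/\alpha(x')\ne1.
\]
Then $\rmh(\tau)\le fH$, $\rmh(\beta)\le2H$ and $|\log\beta|\le\rme^{-3H_0/2}$. The number $\Lambda=g\log\tau+\log\beta$ satisfies $|\Lambda|\le\rme^{-L}$.

We use Proposition \ref{P} with $s=0$ and $k=1$. For $(v,v')\in\Z^2$, put $w=gv'-v$ and $X=\tau^v\beta^{v'}$, so that
\[
g\log X=w\log\beta+v\Lambda.
\]
Let $\Sigma_0$ be the box $0\le v<S$, $0\le v'<fS$. Take $\eta(w)=g^{-1}w\log\beta$ and
\[
B=6,\quad T=1,\quad U=1000fSH\le L/3,\quad\Omega=K=J=2U/H_0=4000afS.
\]
On $\Sigma^*$ we have $|v|\le g$, $|w|\le L^2$ and $\rmh(X)\le6fSH$. This gives (i) and (ii).

Since $S\le g$, the map $w$ is injective on $\Sigma_0$. So is $X$, because $|\log\beta|\ge\rme^{-2H}>S|\Lambda|$ by \eqref{Liou}. Thus (iii) holds. We obtain $fS^2\le48K=192000\,afS$, which is false. Hence $g<3000S\le10^{10}d'/d$.
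\end{proof}

\subsection{Exponents of comparable size}

\begin{proposition}\label{block}
Let $k,q,a,M$ be integers, all at least $2$, with $k\le4\log L$, $q^k\ge L^2$ and $aM\le L^{4/5}$. Put
\[
g=10^{10}a,\qquad B=\Bigl\lceil\frac{2000\log(aM)}{\log q}\Bigr\rceil,\qquad S=4000\,aBk^3q^2.
\]
Assume that
\begin{equation}\label{condM}
M\ge300Bk^2S\qquad\text{and}\qquad M\ge S\min\{g^k,g!\}.
\end{equation}
Then fewer than $k$ exponents lie in $[M,aM]$.
\end{proposition}

\begin{proof}
Suppose that $d_1,\dots,d_k$ are distinct exponents in this interval, with bases $x_1,\dots,x_k$. Put $\alpha_i=\alpha(x_i)$ and $Q=d_1\cdots d_k$. We use Proposition \ref{P} with $s=1$. For $(v,v')\in\Z^k\times\Z^k$, put
\[
z=Q\sum_i\frac{v_i}{d_i},\qquad w_i=d_iv_i'-v_i,\qquad X=\prod_ix_i^{v_i}\alpha_i^{v_i'}.
\]
By \eqref{delta},
\begin{equation}\label{logX2}
\log X=\frac LQ\,z+\sum_i\frac{\log\alpha_i}{d_i}\,w_i+\sum_i\frac{v_i\,\delta(x_i)}{d_i}.
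\end{equation}
The first two terms on the right define $\xi(z)$ and $\eta(w)$.

On the box $0\le v_i,v_i'<S$, the values of $z/Q$ lie in $[0,kS/M)$. Cut this interval into $E=q^k$ equal parts. Let $\Sigma_0$ be the set of points of the box corresponding to the most frequent part. Then $\sharp\Sigma_0\ge S^{2k}/E$. Choose
\[
U=100Bk^2SH\le L/3,\qquad J=2U/H_0=400\,aBk^2S,\qquad K=kJ,
\]
\[
T=\Bigl\lceil\frac{4U}{\log E}\Bigr\rceil,\qquad\Omega=\Bigl\lfloor\frac U{40k\log(aM)}\Bigr\rfloor.
\]
Since $H_0\ge L^{1/5}/4$ and $k\le4\log L$, we have $\Omega\ge K$. We also have $T/\Omega\le1+320\log(aM)/\log q$ and $q\le M$. So \eqref{par} holds.

\medskip\noindent$\bullet$ {\bf Conditions (i) and (ii).}
As $k+2\le2k$, on $\Sigma^*$ we have
\[
|v_i|,|v_i'|\le2kS,\qquad\frac{|z|}Q\le\frac{2k^2S}{ME}\le\frac12,\qquad|w|\le L^2,\qquad\rmh(X)\le4k^2SH.
\]
The last sum in \eqref{logX2} has absolute value at most $\rme^{-L}\le\rme^{-2U}$. From $E\ge L^2$ and \eqref{close} we get
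\[
\rme B|\xi(z)|\le U/E\le E^{-1/2}\le\rme^{-2U/T},
\]
\[
B|\eta(w)|\le4Bk^2S\,\rme^{-3H_0/2}\le\rme^{-H_0}=\rme^{-2U/J}.
\]
This is (i). The three numbers in (ii) are at most $5Bk^2SH$, $\Omega(1+k\log(aM))$ and $6k(U/H_0)\log L$ respectively. Each of these is at most $U/20$.

\medskip\noindent$\bullet$ {\bf Condition (iii).}
Let $\ell_i$ be the least common multiple of the $d_j$ with $j\ne i$. By Lemma \ref{gcd}, $\gcd(d_i,\ell_i)$ is a least common multiple of $k-1$ integers not exceeding $g$. So \eqref{condM} gives $d_i/\gcd(d_i,\ell_i)\ge S$. If $z=0$, then $v_i\ell_i/d_i$ is an integer, so this quotient divides $v_i$. Therefore $z$ determines $v$ on $\Sigma_0$, and $(z,w)$ is injective there.

If an element of $\Sigma_0-\Sigma_0$ has $X=1$, then \eqref{logX2} gives
\[
|z|\le2Q\rme^{-H_0}\le2L^k\rme^{-H_0}<1.
\]
Hence $z=0$ and $v=0$. On a fibre of $X$ in $\Sigma_0$, therefore, $z$ is constant and each $w_i$ takes at most $S$ values. An affine subspace $A$ projects injectively onto some $\dim A$ coordinates. So it contains at most $S^{\dim A}\le K^{\dim A}$ points of the fibre.

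\medskip
Proposition \ref{P} now gives $S^{2k}/E\le8^{k+1}B\Omega K^k$. Since $8B\Omega\le L^2\le q^k$, we deduce $S^2/(8K)\le q^2$. But $S^2/(8K)=\frac54q^2$, a contradiction.
\end{proof}

\subsection{End of the proof}

\noindent(a) Take $q=a=2$ and $k=\lceil3\log L\rceil$. Then $g$ is an absolute constant, $B\ll\log M$ and $S\ll k^3\log M$. So \eqref{condM} holds as soon as $M/(\log M)^2$ exceeds a suitable constant times $k^5$. This is the case for
\[
M\ge M_0:=\bigl\lceil c_0(\log L)^5(\log\log L)^2\bigr\rceil,
\]
where $c_0$ is a suitable absolute constant.

The range $[M_0,L^{3/4}]$ is covered by $O(\log L)$ intervals $[M,2M]$. By Proposition \ref{block}, it contains $O((\log L)^2)$ exponents. The exponents below $M_0$ are at least $2$, and they are pairwise coprime by Lemma \ref{small}. So there are at most $\pi(M_0)$ of them. With Lemma \ref{large} we conclude that
\[
\nu(N)\le\pi(M_0)+O((\log L)^2)+1\ll(\log L)^5\log\log L.
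\]

\medskip
\noindent(b) Since $\epsilon$ is arbitrary, it is enough to count the exponents $d\ge L^\epsilon$, where $0<\epsilon<1/2$ and $N$ is large in terms of $\epsilon$. Take
\[
k=\lceil16/\epsilon\rceil,\qquad q=\lceil L^{\epsilon/8}\rceil,\qquad a=\lceil L^{\epsilon/(4k)}\rceil.
\]
Let $L^\epsilon\le M\le L^{3/4}$. Then $aM\le L^{4/5}$, $B\ll_\epsilon1$ and $Sg^k\ll_\epsilon L^{3\epsilon/4}$. So \eqref{condM} holds. The range $[L^\epsilon,L^{3/4}]$ is covered by $O(k/\epsilon)$ intervals $[M,aM]$, and each contains fewer than $k$ exponents. Together with Lemma \ref{large}, this gives $O(\epsilon^{-3})$ exponents in all. The proof of Theorem \ref{T2} is complete.

\end{document}
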